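\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\g}{\mathfrak g}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bH}{\mathbf H}
\newcommand{\Ca}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\Ra}{\mathcal R}
\newcommand{\Ka}{\mathcal K}
\newcommand{\Na}{\mathcal N}
\newcommand{\Oa}{\mathcal O}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
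\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title{On semisimple symmetric tensor categories in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the linearly reductive invariantless Lie algebras in the Verlinde category $\Ver_p$ for all primes $p$ larger than an absolute constant. They are the direct sums of the Lie algebras attached to simple algebraic groups with Coxeter number less than $p$. This proves, for all but finitely many primes, the classification of semisimple symmetric tensor categories of moderate growth conjectured by Coulembier, Etingof and Ostrik. No assumption is made on the fusion rules or on the size of the category.
\end{abstract}

\maketitle

\section{Introduction}

A semisimple tensor category is often determined by its Grothendieck semiring up to a few parameters. This was shown for type $A$ by Kazhdan and Wenzl \cite{KW}, and for braided categories of type $BCD$ by Tuba and Wenzl \cite{TW}. One would like to have a classification in which the semiring is not prescribed. For symmetric categories of moderate growth in characteristic $0$ this is Deligne's theorem \cite{D2}. In characteristic $p$ the symmetric problem is much closer to the braided one. The reason is that the fusion rules of a quantum group at a $p$-th root of unity are then realized by a symmetric category $\Ver_p(G)$, see \cite{GK}. We show that for large $p$ these categories and ordinary groups account for everything.

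By theorems of Ostrik \cite{O} and of Coulembier, Etingof and Ostrik \cite{CEO1}, a semisimple symmetric tensor category of moderate growth comes from a linearly reductive group scheme in $\Ver_p=\Ver_p(SL_2)$. A classification was conjectured in \cite[Section 4]{CEO2}. It was reduced there to a statement about Lie algebras in $\Ver_p$ which have no trivial summand and whose modules are completely reducible. Each of them should be a direct sum of algebras $\Lie_p(G)$, the images in $\Ver_p$ of simple Lie algebras with their principal $SL_2$. A general theory of Lie algebras in this setting is developed in \cite{ACEOPS}. Simple algebras of small length are studied by Newton \cite{N}, who also found some which do not come from ordinary Lie algebras. We know of no classification without a restriction on the length.

Our main result, Theorem \ref{main}, says that the conjecture holds for every prime $p\geq p_0$. The constant $p_0$ does not depend on the Lie algebra, whose size is allowed to grow arbitrarily fast with $p$. We do not compute $p_0$, and the conjecture remains open for the finitely many primes below it.

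As in \cite{TW}, the proof is organized around the eigenvalues of one operator on a second tensor power, here the Casimir tensor $\Om$ on $S^2\g$. The main difference is that the number of eigenvalues is not given in advance, nor is an invariant form. We obtain the form from the de Rham cohomology of the group of $\g$. This combines the arguments of Cartier and of Chevalley and Eilenberg with the Koszul complexes of \cite{E}, and yields an analog of Kostant's theorem on exponents \cite{Ko}. We then prove that $\Om$ has at most three eigenvalues on the complement of the unit. This is the property on which Vogel's universal formulas rest. A relation found by Vogel \cite{V} leaves three families. In two of them we construct the matrix algebra of a vector representation. The third is Deligne's exceptional series \cite{D1}, where we show that $\g$ has bounded size.

These last steps use idempotents of Jones--Wenzl type and extremal elements in the sense of \cite{CSUW}. For ordinary Lie algebras, the traces of these idempotents were computed by Landsberg and Manivel \cite{LM1,LM2}. Our matrix algebra is modeled on the quotient by the Joseph ideal. Parameters are excluded by nilpotent elements with nonzero trace, as in \cite{TW}. Two series related to the exceptional one have been shown to be finite by computer calculations, see \cite{We}.

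The paper is organized as follows. Section \ref{forms} produces the invariant form, and Section \ref{square} decomposes $S^2\g$. Both are valid for all $p\geq 7$. In Section \ref{idem} we pass to characteristic $0$ by an ultraproduct and construct the idempotents. Sections \ref{classical} and \ref{exceptional} treat the classical and the exceptional parameters. The classification is proved in the last section.

\section{Definitions and notation}

All categories are linear, idempotent complete, rigid and symmetric. We write morphisms as multilinear expressions in elements. A repeated variable stands for its polarization, and $\sum_a$ denotes contraction with the inverse of a given bilinear form. The flip is denoted by $\sigma$. If $\g$ has a nondegenerate form, we identify $u\otimes v$ with the operator $x\mapsto (v,x)u$.

\subsection{The Verlinde category}
We refer to \cite{E,CEO2} for the following facts. Let $k$ be algebraically closed of characteristic $p\geq7$. The category $\Ver_p$ is the semisimplification of the category of tilting modules of $SL_2$. Its simple objects are $L_1=\one,L_2,\dots,L_{p-1}=\Pi$, where $\Pi$ is an odd line. We have $\La^iL_i=\one$ and, for $i\geq2$, $S^{p-i}L_i=\Pi^{p-i}$; all higher exterior and symmetric powers of degree less than $p$ vanish, and $S(L_i)$ has finite length. The Lie algebra $L_3$, the image of $\fsl_2$, acts on all objects, compatibly with morphisms and tensor products. This \emph{canonical action} is trivial only on sums of copies of $\one$ and $\Pi$. One has $U(L_3)=\bigoplus_{i\text{ odd}}L_i\otimes L_i^*$.

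A Lie algebra $\g$ in $\Ver_p$ is understood to satisfy the PBW theorem. It is \emph{invariantless} if $\Hom(\one,\g)=0$. It is \emph{linearly reductive} if the category $\Rep\g$ of its modules in $\Ver_p$ is semisimple. Let $G$ be a simple algebraic group with Coxeter number less than $p$. Its Lie algebra is a tilting module for a principal $SL_2$. The image $\Lie_p(G)$ in $\Ver_p$ is invariantless and linearly reductive.

\subsection{The Casimir tensor}
Suppose $\g$ has a nondegenerate invariant symmetric form, and that its Killing form is $2h(\,,)$. Put $d=\dim\g$. Let $\Om=\sum_a a\otimes a$, acting on a tensor product of two modules, and let $\Delta u=\sum_a[u,a]\otimes a$. The Jacobi identity gives
\begin{equation}\label{jacobi}
\Om(x\otimes y-y\otimes x)=-\Delta[x,y].
\end{equation}
Hence the eigenvalues of $\Om$ on $\La^2\g$ are among $0$ and $-h$. On invariant multilinear forms on $\g$ we have
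\begin{equation}\label{sum}
\textstyle\sum_{j\neq1}\Om_{1j}=-2h .
\end{equation}

\section{Invariant forms}\label{forms}

In this section $\g\neq0$ is an invariantless linearly reductive Lie algebra in $\Ver_p$. As an object, let $\g=L_{i_1}\oplus\dots\oplus L_{i_r}$.

\begin{proposition}\label{derham}
Let $j\leq p-2$. Then $H^j(\g,X)=0$ for each module $X$ with $X^\g=0$. Moreover $(\La^j\g^*)^\g$ is the part of degree $j$ of $\bigotimes_{\nu}(\one\oplus\Pi^{p-i_\nu})$, where the second summand has degree $i_\nu$.
\end{proposition}

\begin{proof}
Here $H^j$ is computed by the Chevalley--Eilenberg complex. The commutative Hopf algebra $O=U(\g)^*$ has finite length. By PBW its associated graded algebra is $S(\g)^*$. This is isomorphic to $S(\g^*)$, as each $S(L_{i_\nu})$ lives in degrees less than $p$. Lifting the generators gives an isomorphism of algebras $O\cong S(\g^*)$.

The complex $O\otimes\La\g^*$ for the right regular action is the de Rham complex of $O$. So it is the tensor product of the de Rham complexes of the algebras $S(L_{i_\nu})$. By Euler's homotopy, $S(L_i)\otimes\La L_i$ is exact in total degrees prime to $p$. The only other terms are $\one$ and $S^{p-i}L_i\otimes\La^iL_i$. Hence $H^j(\g,O)$ is the object in the statement.

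Write $O=\one\oplus O'$ as a bimodule. Then $O'$ has no trivial constituent for the left action. That action is trivial on de Rham cohomology by Cartan's formula, so $H^j(\g,O')=0$. A module without invariants is a summand of the tensor product of $O'$ with a trivial module. This proves the first claim. Finally $H^j(\g,\one)=(\La^j\g^*)^\g$, by complete reducibility and because invariant cochains are closed.
\end{proof}

In particular $H^1(\g,\one)=0$. So $\g$ is a direct sum of nonabelian simple ideals, which are again linearly reductive. From now on we assume that $\g$ is simple.

\begin{corollary}\label{metric}
The canonical action on $\g$ is given by a nonzero homomorphism $L_3\to\g$, and $L_3$ has multiplicity one in $\g$. We have $(\g^*\otimes\g^*)^\g=\one$, spanned by a nondegenerate symmetric form. Moreover $hd\neq0$.
\end{corollary}

\begin{proof}
A sum of copies of $\Pi$ is abelian, so the canonical action is not trivial. It is inner because $H^1(\g,\g)=0$. As $\g$ is perfect, each invariant bilinear form $\theta$ is symmetric and is determined by $\theta([x,y],z)$. Conversely, an invariant alternating $3$-form is a $2$-cocycle with values in $\g^*$. By Proposition \ref{derham} it is the coboundary of an invariant $\theta$. Thus $(\g^*\otimes\g^*)^\g\cong(\La^3\g^*)^\g=\one^{\oplus m}$, where $m\geq1$ is the multiplicity of $L_3$. Schur's lemma gives $m=1$.

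The pairing of $\Hom(\one,\La^3\g)$ with $\Hom(\La^3\g,\one)$ in the semisimple category $\Rep\g$ is perfect. So the form $([x,y],z)$ has nonzero norm, and this norm is $-2hd$.
\end{proof}

\section{The second tensor power}\label{square}

We now work in $\Rep\g$. In this category simple objects have nonzero dimension and trace forms are nondegenerate. The Casimir element acts by scalars on simple objects, so $\Om$ is always diagonalizable.

If $\g\neq L_3$, then $\La^2\g$ contains $L_3\oplus(L_3\otimes\g/L_3)$. Frobenius--Perron dimensions then show that $\La^2\g\not\cong\g$. We assume $\g\neq L_3$ from now on.

\subsection{Invariant tensors of degree four}
Write $S^2\g=\one\oplus S^2_0\g$. Let $\E$ be the space of self-adjoint endomorphisms of $S^2\g$, viewed as forms $\vp(a,b;c,e)$. It contains $1$, $\Om$ and $\ve=(a,b)(c,e)$. Define $\hat\vp(x,x;y,y)=\vp(x,y;x,y)$. Each $\vp\in\E$ is uniquely a sum $P+R$, where $P$ is totally symmetric and $R$ lies in $\Ra=\{R:\hat R=-R/2\}$. We have
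\begin{equation}\label{hats}
\hat\ve=1,\qquad \hat 1=\tfrac12(1+\ve),\qquad\hat\Om=-\tfrac12\Om,\qquad \widehat{\Om^2}=\Om^2+\tfrac h2\Om .
\end{equation}
The last equation follows from $\tr(\ad x\ad y\ad z)=h([x,y],z)$.

Note that $\Om$ has at least two eigenvalues on $S^2_0\g$. Otherwise it would be a nonzero multiple of $1-\ve$, and the bracket would be injective on $\La^2\g$. So $1,\ve,\Om$ are linearly independent. On $S^2\g$ we have $\tr\Om=hd$ and $\tr\Om^2=3h^2d$.

\begin{lemma}\label{skew}
The space $\Hom(\La^2\g,\g)$ is spanned by the bracket. Each skew-adjoint endomorphism $\vp$ of $S^2\g$ satisfies $\Om\vp=-2h\vp$.
\end{lemma}

\begin{proof}
All $\Om_{ij}$ act by $-h$ on invariant trilinear forms, so the first claim follows from \eqref{jacobi}. It implies that an invariant trilinear form $\chi$ which is symmetric in two variables is totally symmetric. By invariance $\chi([x,y],x,y)=0$.

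The form $\vp$ is a sum of two terms. Each is alternating in one of the pairs of variables $(1,3)$, $(2,4)$ and symmetric in the other. As $\Om_{13}=\Om_{24}$ on invariants, \eqref{jacobi} shows that $(\Om_{13}\vp)(x,x;y,y)$ is a sum of terms $\chi([x,y],x,y)$. The same holds for $\Om_{14}$. Now use \eqref{sum}.
\end{proof}

\subsection{Invariant tensors of degree five}
For $\vp\in\E$ and an invariant form $N$ on $S^2\g\otimes\La^3\g$ put
\[
\delta\vp(x,x;a,b,c)=\sum_{\rm cyc}\vp(x,x;[b,c],a),\qquad
\partial N(x,x;u,a)=N(x,x;a,\Delta u).
\]
We let $\Om$ act on $N$ through the factor $S^2\g$. Call $N$ \emph{null} if $N(x,y;x,y,z)=0$.

\begin{lemma}\label{five}\
\begin{enumerate}
\item $\delta\partial N=2(h-\Om)N$.
\item If $\vp\in\E$ and $\delta\vp$ is null, then $\vp$ is a linear combination of $1$ and $\ve$.
\item If $R\in\Ra$ and $\tr(R\Om)=0$, there is a null $N$ with $\partial N=6hR$.
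\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{jacobi}, $\delta\partial=-2(\Om_{34}+\Om_{35}+\Om_{45})$. Now use that the Casimir elements of the first two and of the last three variables agree on $N$.

(b) Let $\eta_\vp=\vp([z,x],x;y,y)$ and write $\vp=P+R$. Invariance under $\ad x$ and $\ad y$ gives $P(x,y;[x,y],z)=\eta_P/2$ and $R(x,z;y,[x,y])=R(y,z;x,[x,y])=\eta_R/2$. Hence $R(x,y;[x,y],z)=-\eta_R$, and
\[
\delta\vp(x,y;x,y,z)=\tfrac52\eta_P-2\eta_R .
\]
If this vanishes, then $5P-4R$ is invariant in its first two variables alone. By Corollary \ref{metric} it is a multiple of $\ve$. So $P$ and $R$ are multiples of the two components of $\ve$.

(c) Let $K(a,e;b,c)=\frac23(R(a,b;c,e)-R(a,c;b,e))$. This has the symmetries of a curvature tensor, and $K(x,u;x,a)=R(x,x;u,a)$. Our assumption and Lemma \ref{skew} give $K(\Delta u;b,c)=0$. So $\Om_{13}$ kills the part of $R$ which is alternating in the variables $1,3$. The symmetric part is $\hat R=-R/2$. Thus \eqref{sum} becomes $\Om R-\widehat{\Om R}=-2hR$. Put
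\[
N(x,x;a,b,c)=\sum_{\rm cyc}\big(K(x,[b,c];x,a)+K(x,[x,a];b,c)\big).
\]
This arises by setting $e=x$ in a form which is alternating in $e,a,b,c$. Hence $N$ is null.

Now substitute $\Delta u$ for $b\otimes c$. The first three terms give $2hR-2\Om R$. The other three give $2\sum_bK(x,[x,[u,b]];b,a)$. Here the skew part of $\ad x\ad u$ contributes nothing, by the Bianchi identity and $K\Delta=0$. The symmetric part gives $2\widehat{\Om R}$. The total is $6hR$.
\end{proof}

\begin{proposition}\label{curv}
The number $h$ is not an eigenvalue of $\Om$ on $S^2\g$, and $\Ra$ is spanned by $1-\ve$ and $\Om$.
\end{proposition}

\begin{proof}
As $\tr\Om^2\neq0$, we have $\Ra=k\Om\oplus\Om^\perp$. For $R\in\Om^\perp$, Lemma \ref{five} gives a null $N$ with
\begin{equation}\label{star}
(h-\Om)N=3h\,\delta R .
\end{equation}
Suppose that the eigenspace $Z$ for $h$ is nonzero, and let $\vp_Z$ be its projection. By \eqref{star}, $\delta(\vp_ZR)=0$. No nonzero combination of $1$ and $\ve$ is supported on $Z$. Hence $\vp_ZR=0$ by Lemma \ref{five}(b).

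It follows that any $\vp\in\E$ which is supported on $Z$ and has trace $0$ is orthogonal to $\Ra$. Such a $\vp$ is totally symmetric, and \eqref{sum} gives $3h\vp=-2h\vp$. So $\vp=0$. Together with Lemma \ref{skew}, this shows that $Z$ is simple.

Let $\rho:\La^3\g\to\g\otimes\g$ be the map $a\wedge b\wedge c\mapsto\sum_{\rm cyc}[b,c]\otimes a$. By \eqref{jacobi}, $\rho^*\rho$ vanishes where the Casimir element equals $6h$. That part of $\g\otimes\g$ is $Z$. Hence $(\vp_Z\rho)^*(\vp_Z\rho)=0$. As $Z$ is simple, $\vp_Z\rho=0$. This says $\delta\vp_Z=0$, which contradicts Lemma \ref{five}(b).

So $h-\Om$ is invertible. By \eqref{star} and Lemma \ref{five}(b), $(h-\Om)^{-1}R$ is a combination of $1$ and $\ve$. Thus $R$ is a combination of $1$, $\ve$ and $\Om$.
\end{proof}

\subsection{Eigenvalues}
By the last proposition, each $\vp\in\E$ determines scalars $A,B$ with $\vp-\hat\vp=A(1-\ve)+B\Om$. Equivalently,
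\begin{equation}\label{swap}
\vp(a,b;c,e)-\vp(a,c;b,e)=A\big((a,c)(b,e)-(a,b)(c,e)\big)+B([a,e],[b,c]).
\end{equation}

\begin{theorem}\label{three}
The operator $\Om$ has two or three eigenvalues on $S^2_0\g$, none of them equal to $0$, $h$ or $-2h$. If there are three, their sum is $-h$ and none equals $-2h/3$. If there are two, their sum is $-h/3$. Each eigenspace is simple unless its eigenvalue is $-2h/3$.
\end{theorem}

\begin{proof}
Let $\vp=P+R\in\E$ be supported on the $\la$-eigenspace in $S^2_0\g$. Symmetrize the equation $\Om P+\Om R=\la\vp$. By \eqref{sum}, the symmetrization of $\Om P$ is $-\frac{2h}3P$. Using \eqref{hats} we obtain
\begin{equation}\label{diamond}
\tfrac12(3\la+2h)\vp=B\,\Om(\Om+h+\la)+A(2h+\la-\la\ve).
\end{equation}
Choose $\vp$ with $\tr\vp\neq0$. Then $(A,B)\neq(0,0)$, since $\tr(\ve\hat\vp)=\tr\vp$ and $\tr(\ve\vp)=0$. Every other eigenvalue $\mu$ satisfies
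\begin{equation}\label{other}
B\mu(\mu+h+\la)+A(2h+\la)=0 .
\end{equation}
If $B=0$, this forces $\la=-2h$, and then $\vp\in k\ve$, which is impossible. So there are at most three eigenvalues, and three have sum $-h$. If $\la=-2h/3$, then \eqref{diamond} is a quadratic equation for $\Om$.

If there are only two eigenvalues $\la,\mu$, apply \eqref{hats} to the relation $(\Om-\la)(\Om-\mu)\in k\ve$. This gives $\la+\mu=-h/3$ and
\begin{equation}\label{exc}
\Om^2+\tfrac h3\Om=-\tfrac12\la\mu\,(2+\ve).
\end{equation}

If $\la=-2h$, then \eqref{other} gives $\mu\in\{0,h\}$. If $\la=0$, then \eqref{diamond} on $\one$ gives $A=-hB$, so $\mu\in\{-2h,h\}$. In both cases the eigenvalues would be just $0$ and $-2h$, whose sum is not $-h/3$. The last claim follows from \eqref{diamond} and Lemma \ref{skew}.
\end{proof}

We denote the eigenvalues by $\la_0,\la_1,\la_2$, the eigenspaces by $Z_i$, and their projections by $\vp_i$, with constants $A_i,B_i$. If there are only two eigenvalues, we put $\la_2=-2h/3$ and $Z_2=0$. Then $\sum\la_i=-h$ in all cases, and $B_i\neq0$ if $Z_i\neq0$. For $\{i,j,l\}=\{0,1,2\}$ we have
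\begin{equation}\label{AB}
\begin{gathered}
A_i(2h+\la_i)=B_i\la_j\la_l,\qquad 2B_i(\la_i-\la_j)(\la_i-\la_l)=3\la_i+2h,\\
A_i+hB_i=\la_i\dim Z_i/(2hd).
\end{gathered}
\end{equation}
The first two equations come from \eqref{diamond}, and the third from $\tr((\vp_i-\hat\vp_i)\Om)$.

\section{Extremal idempotents}\label{idem}

\subsection{Passage to characteristic zero}
Suppose we are given a simple algebra $\g_p\neq L_3$ as above for infinitely many primes $p$. Let $\Ca$ be an ultraproduct of the categories $\Rep\g_p$ for a nonprincipal ultrafilter. It is linear over an algebraically closed field $\mathbb K$ of characteristic $0$. Its Lie algebra $\g$ satisfies the results of Section \ref{square}. The morphism spaces of $\Ca$ may be infinite dimensional.

An \emph{extension} of a category is a linear symmetric monoidal functor to a nonzero category. Every extension of $\Ca$ is faithful, since nonzero morphisms $\one\to X$ split in $\Ca$. Let $J$ be the operator $\Om$ on a product of two objects of $\Ca$, and let $z\in\mathbb K$. Then $J-z=T(J-z)^2$ for some $T$. So in every extension
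\begin{equation}\label{ss}
(J-z)^2G=0\quad\text{implies}\quad(J-z)G=0 .
\end{equation}

We use one result from the theory of Vogel's algebra $\La$ of trivalent diagrams; see \cite[Section 8]{V}, and \cite{KS} for a survey. Let $t=\alpha_0+\alpha_1+\alpha_2$ and $\omega=\prod(t+\alpha_i)$. Vogel constructs a homomorphism from $\mathbb Q[t]+\omega\,\mathbb Q[\alpha_0,\alpha_1,\alpha_2]^{S_3}$ onto the subalgebra of $\La$ generated by the ladder diagrams. He proves that its kernel contains
\[
t\,\omega\prod_i(2t-3\alpha_i)\prod_{i<j}(\alpha_i+\alpha_j)\prod_{i\neq j}(\alpha_i+2\alpha_j).
\]
Our $\g$ defines a character of $\La$. Its values on ladders are given by the traces of the powers of $\Om$, so it is evaluation at $\alpha_i=-\la_i$. By Theorem \ref{three} we get

\begin{proposition}\label{lines}
If $\Om$ has three eigenvalues on $S^2_0\g$, then two of them have ratio $-1$ or $-2$.
\end{proposition}

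\subsection{Adjoining elements}\label{adjoin}
To adjoin an element $e$ of an object $U$, replace $\Hom(X,Y)$ by $\bigoplus_n\Hom(S^nU\otimes X,Y)$. Relations are imposed by dividing by a tensor ideal.

Let $U$ be a module over a Lie algebra with Casimir tensor $\Om$. We call $e$ \emph{extremal} of type $\la$ if $\Om(e\otimes e)=\la\,e\otimes e$. Unless stated otherwise, the form is scaled so that $\la=2$. For $U=\g$ the condition then reads $[e,[e,x]]=-2(e,x)e$.

An \emph{extremal idempotent} is an element $\pi_n\in\End(U^{\otimes n})$ with two properties. It is killed on both sides by all $\sigma_{ij}-1$ and $\Om_{ij}-2$, and $1-\pi_n$ lies in the left and in the right ideal generated by these elements. Let $Y_n$ be its image.

Adjoin extremal elements $e\in U$ and $f\in U^*$, and put $s=(e,f)$. The morphisms $X\to X'$ of bidegree $(n,n)$ are then the morphisms $Y_n\otimes X\to Y_n\otimes X'$, and $s^n$ corresponds to $\pi_n$. If all $\pi_n$ exist and are nonzero, then $s$ is not nilpotent. In that case imposing $s=1$ gives an extension.

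The same argument applies to the symmetrizers, whose partial traces are $(\dim U+n)/(n+1)$. So if $U\neq0$ and $\dim U$ is not a negative integer, then $\one$ is a summand of $U$ in some extension.

Let $e,e'\in\g$ be extremal of different types. Then $(e,e')^2=0$. Applying $\g$ to $e$ once and twice gives
\begin{equation}\label{theta}
(e,e')[e,e']=0,\qquad [e,e']\otimes[e,e']=(e,e')\,\Om(e\cdot e'),
\end{equation}
where $e\cdot e'=\frac12(e\otimes e'+e'\otimes e)$.

\subsection{Inductive formulas for idempotents}
Suppose $\pi_1,\dots,\pi_n$ exist, and let $J=\sum_{i\leq n}\Om_{i,n+1}$ on $Y_n\otimes U$. We write $\pi_n(u_1\otimes\dots\otimes u_n)$ as a product. For $y\in Y_{n-1}$ and $w=\sum w'\otimes w''$ let $yw=\sum yw'\otimes w''$.

Let $\Ka$, $\Na$ and $\Oa$ be spanned by the $yw$ with $w$ in $\La^2U$, in $(\Om-2)S^2U$ and in $\Om\La^2U$ respectively. Inclusions between such spans mean factorizations of morphisms.

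\begin{lemma}\label{JW}\
\begin{enumerate}
\item $(J-n+1)\Ka\subset\Na+\Oa$, and $J(yw)\equiv y\,\Om w$ modulo $\Oa$ for $w\in(\Om-2)S^2U$.
\item Let $Q$ be a polynomial such that $Q(J)$ kills $\Ka+\Na$, both for $U$ and for $U^*$. Then $(J-2n)Q(J)=0$. If $Q(2n)\neq0$, then $\pi_{n+1}=Q(J)/Q(2n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $J(u^{n-1}w)=u^{n-1}\Om w+(n-1)u^{n-2}\sum w'\,\Om(u\otimes w'')$. Modulo $\Na+\Oa$ we may replace $\Om$ by $1+\sigma$, which gives the first claim. Modulo $\Oa$ we may replace $\Om(u\otimes w'')$ by $\Om(w''\otimes u)$. For symmetric $w$ the sum then becomes $\frac12\sum_a a(w'w'')\otimes au$. This vanishes if $w$ has image $0$ in $Y_2$. Part (b) follows since $J-2n$ factors through $\Ka+\Na$.
\end{proof}

Now let $U=\g$. Choose an eigenvalue with $Z_0\neq0$ and normalize it to $\la_0=2$. Put $\beta_j=-\la_j$ for $j=1,2$. Then $h=\beta_1+\beta_2-2$ and $\pi_2=\vp_0$.

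\begin{lemma}\label{Qn}
For $U=\g$ and $n\geq2$, Lemma \ref{JW}(b) applies to
\[
Q_n(z)=(z-n+1)(z+\beta_1)(z+\beta_2)(z+h)(z+n+h)(z+2n+2h-2).
\]
\end{lemma}

\begin{proof}
The Casimir element acts on $Y_n$ by $2n(n+h-1)$. So the last factor kills the span $\mathcal F$ of the elements $y\sum a\otimes a$. The first three factors map $\Ka+\Na$ into $\Oa+\mathcal F$.

Now $\Oa$ is the image of the map $\Delta_n:y\otimes u\mapsto y\,\Delta u$ on $Y_{n-1}\otimes\g=Y_n\oplus(\Ka+\Na)$. On $Y_n$ this map is a multiple of $y\mapsto\sum ay\otimes a$, whose image is killed by $J+h$. It vanishes on $\Na$, as in the last proof. Comparing Casimir elements gives $(J+n+h)\Delta_n=\Delta_n(J-n+2)$. So $(J+n+h)\Delta_n\Ka\subset\Delta_n\Oa$. Finally $\Delta_n(y\,\Delta u)=-2yu\sum a\otimes a$ lies in $\mathcal F$.
\end{proof}

\subsection{Matrix representations}
Let $n\geq2$ and suppose that $\pi_n$ exists. We describe endomorphisms of $Y_n\otimes\g$ as operators on $\g$ depending on $e$ and $f$, omitting the powers of $s$. Let $H=[e,f]$, and let $E,F,\bH$ be the adjoint actions of $e,f,H$. Define $D_j$ by $(y,D_jx)=\vp_j(e,x;f,y)$. Put
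\begin{gather*}
u_e=e\otimes f,\qquad u_f=f\otimes e,\qquad u_H=\tfrac12H\otimes H,\\
u_+=EF-2u_e-2u_H,\qquad u_-=FE-2u_f-2u_H,\\
u_j=(\beta_j+2)\big(D_j+B_ju_-+(A_j+2B_j)u_f\big),\qquad c_j=(\beta_j+2)(1-\beta_{3-j})B_j .
\end{gather*}
Then $\bH=2u_e+u_+-u_--2u_f$. Transposition exchanges $u_e$ with $u_f$ and $u_+$ with $u_-$. It fixes $u_H$ and, by \eqref{swap}, also $u_1$ and $u_2$.

\begin{lemma}\label{table}
These seven elements have sum $1$, and
\begin{align*}
Ju_e&=2nu_e+u_++2u_H,& Ju_j&=-\beta_ju_j+c_ju_-,\\
Ju_+&=(n-1)u_++(h-2)u_H+\beta_1u_1+\beta_2u_2+u_-,& Ju_-&=-(n+h)u_-+(2h-4)u_f,\\
Ju_H&=-hu_H+\tfrac12u_-+2u_f,& Ju_f&=-2(n+h-1)u_f .
\end{align*}
The partial traces over $\g$ are $1$ for $u_e,u_H,u_f$, and $2h-4$ for $u_\pm$, and $(2h-4)c_j/\beta_j$ for $u_j$.
\end{lemma}

\begin{proof}
For $X\in\End(\g\otimes\g)$ define $[X]$ by $(y,[X]x)=(X(e\otimes x),f\otimes y)$. Then
\[
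J[X]=[\Om X]+(n-1)\bH[X].
\]
We have $[\sigma]=u_e$, $[\ve]=u_f$, $[\Om]=\bH$, $[\Om\sigma]=EF$ and $[\vp_j]=D_j$. This gives $Ju_e$ and $Ju_f$.

From $E^2=-2e\otimes e$ and $[E,[E,F]]=-2sE$ we get $EFE=sE-e\otimes H+H\otimes e$. Hence
\begin{equation}\label{HEF}
\bH EF=sEF+2s\,e\otimes f-H\otimes H,
\end{equation}
and likewise $\bH FE=FE\bH=-u_--4u_f$. Thus $(J+h)FE=-(n-1)(u_-+4u_f)$. The operator $y\otimes x\mapsto\sum axy\otimes a$ equals $FE+2(n-1)u_H$, and it is killed by $J+h$. These two equations give $Ju_H$ and $Ju_-$.

The products $e\cdot[e,y]$ and $f\cdot[f,y]$ lie in $Z_0$. So $FD_j=0$, and \eqref{swap} gives $ED_j=B_jE\bH-A_jH\otimes e$. Therefore $\bH D_j=B_ju_-+(2A_j+4B_j)u_f$. Together with \eqref{AB} this gives $Ju_j$.

On $S^2\g$ we have $\Om=2-\sum(\beta_j+2)\vp_j-(2h+2)\ve/d$. The component of this equation in $\Ra$ gives
\[
\textstyle\sum(\beta_j+2)B_j=-\frac32,\qquad\sum(\beta_j+2)A_j=1+(2h+2)/d .
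\]
Applying $[\ ]$ to the same equation then shows that the seven elements have sum $1$. Moreover \eqref{AB} yields
\begin{equation}\label{csum}
c_1+c_2=h-\tfrac32,\qquad 2(\beta_1c_1+\beta_2c_2)=3\beta_1\beta_2-h-6 .
\end{equation}
Now $Ju_+$ follows from $J1=n\bH$. The traces follow from $\tr EF=2h$, $\tr D_j=\dim Z_j/d$ and \eqref{AB}.
\end{proof}

The matrix in this lemma is triangular, and $Q_n(J)$ is a multiple of its eigenvector for $2n$. Put
\[
\xi=1-\frac{2n(2n+h+1)}{(2n+\beta_1)(2n+\beta_2)}.
\]
If $Q_n(2n)\neq0$, we find with the help of \eqref{csum} that
\begin{equation}\label{pin}
(n+1)\pi_{n+1}=(n+1)u_e+u_++u_H+\sum_j\frac{\beta_ju_j}{2n+\beta_j}+\xi u_-+\frac{(h-2)\xi+1}{2n+h-1}u_f .
\end{equation}
Taking the partial trace gives
\begin{equation}\label{trace}
\tr_\g Q_n(J)=2(2n+h)(3n+h)(2n+h+1)(n+h-1)\prod_j(2n+2h-\beta_j).
\end{equation}
The entries of the matrix are polynomials in $n$, so \eqref{trace} also holds if $Q_n(2n)=0$.

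\section{Parameters of classical type}\label{classical}

We say that $\g$ has \emph{classical parameters} if the $\la_i$ are distinct and can be labeled so that $Z_0\neq0$ and either $\beta_1=-\beta_2$ or $\beta_1=-2\beta_2$. The goal of this section is

\begin{theorem}\label{algebra}
Suppose $\g$ has classical parameters. Then $U(\g)$ has a quotient algebra $M$ of one of the following forms: $M=\one\oplus\g$, or $M=\one\oplus\g\oplus Z_0$ with an anti-involution whose skew part is $\g$.
\end{theorem}

We write $A=A_0$ and $B=B_0$, and put $\kappa=-1/(4B)$. We view elements of $S^2\g$ as operators on $\g$. By \eqref{swap},
\begin{equation}\label{assoc}
\kappa\big(\vp_0(z\cdot y)x-\vp_0(x\cdot y)z\big)+\kappa A\big((z,y)x-(x,y)z\big)=\tfrac14[[x,z],y].
\end{equation}

\subsection{Type $A$}
Let $\beta_1=-\beta_2$, so that $h=-2$. No $\la_j$ equals $-2h=4$, so $\pi_3$ exists. It is nonzero by \eqref{trace}.

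Take $n=3$ in Lemma \ref{table}. The diagonal entries at $u_+$ and $u_H$ both equal $2$, and they are linked by $h-2\neq0$. So they form a Jordan block. By \eqref{ss} its eigenvector vanishes. This eigenvector is the operator $y\otimes x\mapsto\sum axy\otimes a$. As $\g$ is perfect, it acts trivially on $Y_3$.

The canonical action on $\g^{\otimes3}$ factors through $\g$, so $Y_3$ contains $\one$ or $\Pi$. As $Y_3\subset Z_0\otimes\g$, the simple object $Z_0$ is $\g$ or $\Pi\otimes\g$. Its form is symmetric, so $Z_0\cong\g$. Hence there is an invariant commutative product on $\g$ with $(a\circ b,c\circ e)=\kappa\vp_0(a,b;c,e)$. By \eqref{assoc}, the formulas
\[
x.1=x,\qquad x.y=x\circ y+\tfrac12[x,y]+\kappa A(x,y)
\]
make $M=\one\oplus\g$ a cyclic $U(\g)$-module. The annihilator of $1$ is stable under the adjoint action, so it is a two-sided ideal.

\subsection{Type $BCD$}
Let $\beta_1=-2\beta_2$. Then $\beta_1=2h+4$ and $\beta_2=-h-2$, with $h\neq2,-2,-3$. The case $h=-4$ is of type $A$ after relabeling. For $h=-6$ the eigenvalues are $2,8,-4$, and choosing $8$ as $\la_0$ changes $h$ to $-3/2$. So we may assume $Q_2(4)\neq0$, and $\pi_3$ exists. By \eqref{AB}, $B=-1/(2h)$ and $c_1=-2(h+3)^2/(3h+6)$.

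The value $h=-5$ needs a separate argument, which we give first.

\begin{lemma}\label{special}
If $h=-5$, then $\tr(ww'w'')=0$ for $w,w'\in Z_0$ and $w''\in Z_1$.
\end{lemma}

\begin{proof}
The eigenvalues are $2,6,-3$. In this proof we take $6$ as $\la_0$ and rescale. Then $h=-5/3$, $\beta_1=1$ and $\beta_2=-2/3$, and the claim concerns $w,w'\in Z_2$ and $w''\in Z_0$. By \eqref{trace}, all $\pi_n$ exist and have invertible partial traces. So we may set $s=1$, and it suffices to show that $(we,w'e)=0$.

Under the triple $e,H,f$ we have $\g=\fsl_2\oplus\cc\oplus(\mathbb K^2\otimes V)$, with $V$ symplectic. Define $C\in\End\cc$ by $(Cx,y)=\tr_V(xy)$. The operators $u_j$ are supported on $\cc$, and $u_1+u_2=1$ there. In general $Ju=-\sum_a\ad(a)\,\partial_au$, where $\partial_a$ differentiates $f$ along $[a,f]$. For $a$ of positive $H$-weight we have $\partial_au=[\ad a,u]$, and for $a$ of negative weight $\partial_au=0$. So $Ju_j=-Cu_j$ on $\cc$. By Lemma \ref{table}, $u_j$ is the projection onto the ideal $\cc_j=\ker(C-\beta_j)$. The Killing form of $\cc_j$ is $2(h-\beta_j)(\,,)$, so $\cc_j$ is perfect. Also $\dim\cc_1\neq0$.

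Let $x\in\cc_1$ and $y\in\cc_2$. As an operator, $\Om(x\cdot y)$ is $-1\otimes xy$ on $\mathbb K^2\otimes V$ and zero elsewhere. The operator $xy$ is an element of $\La^2V$ with zero bracket. By \eqref{jacobi}, the Casimir tensor of $\cc$ acts on it by $-1/2$. That of $\fsl_2$ contributes $-3/2$. Hence $(\Om+2)(1\otimes xy)$ is the form $-2\tr_V(xyuv)$ in $u,v\in\cc$. This form vanishes if $u$ and $v$ lie in the same ideal, as the other ideal is perfect.

So $\Om(\Om+2)$ preserves $\mathfrak m=\cc_1\cdot\cc_2$, while $\Om\mathfrak m$ lies in a complement of $\mathfrak m$. The polynomial $z(z+2)$ separates the eigenvalues $2,-1,2/3$. Therefore $\Om$ itself preserves $\mathfrak m$, and so it vanishes on $\mathfrak m$. As $\Om$ is invertible, $\mathfrak m=0$. Thus $\cc_2=0$ and $D_2=0$ on $\cc$.

Let $Z^\pm$ be the parts of $Z_2$ of weight $\pm2$; no higher weights occur. Let $G:Z^-\to\cc$ and $G':Z^+\to\cc$ be evaluation at $e$ and at $f$. By \eqref{theta}, $(we,w'e)$ is a nonzero multiple of $(e^2w,w')$, where $e^2$ denotes the action on $Z_2$. So $G^*G$ is invertible, and so is $G'^*G'$. But $G'G^*=D_2|_\cc=0$. Hence $Z^\pm=0$, and $e^2$ kills $Z_2$.
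\end{proof}

\begin{lemma}\label{comm}
For $n=2$ we have $u_e-u_f=\bH/h$.
\end{lemma}

\begin{proof}
For a formal combination $x=\sum x_iu_i$ let $\chi(x)=x_e-x_f-2(x_+-x_-)$. Suppose that $x$ vanishes in $\End(Y_2\otimes\g)$ and $\chi(x)\neq0$. Subtracting the transpose shows that $u_e-u_f$ is a multiple of $\bH$. The trace against $\ad a$ shows that the factor is $1/h$. So we need to find such an $x$.

Take $n=3$ in Lemma \ref{table}. The diagonal entries at $u_1$ and $u_f$ agree, and they are linked by $c_1(2h-4)\neq0$. By \eqref{ss}, $u_f=0$. Its partial trace gives $\pi_3=0$. For the right hand side of \eqref{pin} with $n=2$ we get
\[
\chi=\frac{2(h+5)(\beta_1+2)(\beta_2+2)}{(h+3)(\beta_1+4)(\beta_2+4)} .
\]
This settles the case $h\neq-5$.

If $h=-5$, then $s\,\vp_1(e,f;x,y)=0$ by Lemma \ref{special}. By \eqref{swap} this says that
\[
\Psi=u_1/(\beta_1+2)-A_1-B_1(2u_e+u_++2u_H+u_-+2u_f)
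\]
vanishes. Lemma \ref{table} gives $\chi(J\Psi)=-2B_1(\beta_2+2)\neq0$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{algebra}]
On $M=\one\oplus\g\oplus Z_0$ define
\[
x.1=x,\qquad x.y=\vp_0(x\cdot y)+\tfrac12[x,y]+\kappa A(x,y),\qquad x.w=\tfrac12[\ad x,w]+\kappa\,wx .
\]
We check that $x.(z.m)-z.(x.m)=[x,z].m$. All but two of the components hold by equivariance. The component $\g\to\g$ is \eqref{assoc}. Evaluate the component $Z_0\to Z_0$ on $e\otimes e$ and pair it with $f\otimes f$. It then reads $\kappa(u_e-u_f)=\bH/2$. As $\kappa=h/2$, this is Lemma \ref{comm}.

As before, $M$ is a quotient algebra of $U(\g)$. Right multiplication by $x$ is given by the same formulas with the signs of the brackets changed. So the map with signs $+,-,+$ on the three summands is an anti-involution.
\end{proof}

\section{Parameters of exceptional type}\label{exceptional}

Call an object \emph{finite} if one of its exterior powers vanishes. Sums, tensor products, duals and summands of finite objects are finite. We prove

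\begin{theorem}\label{finite}
If $\g$ does not have classical parameters, then $\g$ is finite.
\end{theorem}

By Proposition \ref{lines} there are just two eigenvalues. We normalize them to $2$ and $-\beta$, and put $a=\beta-4$. Then $h=3a+6$, and \eqref{exc} reads
\begin{equation}\label{exc2}
\Om^2+(\beta-2)\Om=\beta(2+\ve).
\end{equation}
In particular $\tr(\ad x)^4=3\beta(x,x)^2$. It suffices to prove that $\g$ is finite in some extension.

\subsection{Restrictions for parameters}

\begin{lemma}\label{resonance}
The ratio of the two eigenvalues is not of the form $l/m$ with integers $1\leq l<m\leq6$.
\end{lemma}

\begin{proof}
Suppose the eigenvalues satisfy $\la/\la'=l/m$ in lowest terms. If $\beta=-2r$, the zeros in $n>0$ of $Q_n(2n)$ and of \eqref{trace} are
\[
r,\quad 2+2r,\quad \tfrac52+3r,\quad 3+3r,\quad \tfrac72+3r,\quad 4+4r,\quad 6+5r,\quad 7+6r .
\]
The object $Y_2$ is simple. So $Y_n$ exists and has nonzero dimension up to and including the least integer in this list.

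Let $l=1$ and take $r=n=m$. Then $Q_n(2n)=0$, so $Q_n(J)=0$ by \eqref{ss}. This contradicts \eqref{trace}.

For $l\geq2$ the least integers are as follows.
\[
\begin{array}{c|cccccc}
(l,m)&(2,3)&(2,5)&(3,4)&(3,5)&(4,5)&(5,6)\\ \hline
r=m/l&5&7&7&8&9&12\\
r=l/m&5&8&7&9&10&5
\end{array}
\]
So $Y_{m+2}$ for $\la$ and $Y'_l$ for $\la'$ exist and have nonzero dimensions. We describe endomorphisms of $Y_{m+2}\otimes Y'_l$ by extremal elements $e,f$ of type $\la$ and $e',f'$ of type $\la'$. Let $H=[e,f]$ and $H'=[e',f']$, and put
\[
t=(e,e')(f,f'),\qquad v=(H,H'),\qquad w=(e,f')(e',f).
\]
We omit powers of $(e,f)$ and $(e',f')$. The Casimir tensor acts as $J=\sum_a\partial_a\partial'_a$, where the two derivations act on $e$ and on $e'$. Multiplication by $t$ commutes with $J$ up to an additive constant, as it commutes with the Casimir element.

We compute modulo the annihilator of $t$. By \eqref{theta} we may then put $[e,e']$, $[f,f']$, $(e,e')$ and $(f,f')$ equal to $0$. So $v=([e,f'],[e',f])$. Equations \eqref{theta}, \eqref{exc} and \eqref{HEF} give
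\[
vw=0,\qquad v^2=-\tfrac12\la\la'w,\qquad \partial'_Hv=\tfrac12\la v+\tfrac12\la^2w,\qquad \partial'_Hw=\la w .
\]
The last two formulas also hold for $\partial_{H'}$, with $\la'$ in place of $\la$. In degree $(1,1)$ in $(e,e')$ we have $Jw=v$ and $Jv=(\la+\la')v-\frac12\la\la'(1+w)$. By the Leibniz rule we obtain, in degree $(i+1,j+1)$,
\begin{align*}
J1&=(i+1)(j+1)v,\qquad\qquad Jw=v+(i\la+j\la')w,\\
2Jv&=-\la\la'+\big((i+2)\la+(j+2)\la'\big)v+(i\la-\la')(\la-j\la')w .
\end{align*}
This matrix has $w$ as a cyclic vector. Its eigenvalues are $(i+1)\la$, $(j+1)\la'$ and $(i\la+j\la')/2$. For $i=m$ and $j=l-2$ the last two coincide. So by \eqref{ss} the corresponding eigenvector vanishes after multiplication by $t$:
\begin{equation}\label{vanish}
t\Big(2v-\frac{\la}{l-1}-(\la-(l-2)\la')w\Big)=0 .
\end{equation}

We compute the normalized trace $\tau$ of the left hand side. This amounts to replacing $e\otimes f$ by $1/d$ times the identity, and $e^{\otimes2}\otimes f^{\otimes2}$ by $\vp_0/\dim Z_0$, where $Z_0$ belongs to $\la$. By \eqref{swap} and \eqref{AB},
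\[
\tau(t)=\frac1d,\qquad\tau(tv)=-\frac{\la'(A_0+hB_0)}{\dim Z_0}=-\frac{\la\la'}{2hd},\qquad
\tau(tw)=-\frac{A_0+\la'B_0}{\dim Z_0}=\frac{\tau(tv)}{2h+\la+\la'} .
\]
So the trace of \eqref{vanish} is a nonzero multiple of $(2h+(l-1)\la')(2h+\la+l\la')$. As $h=-3(\la+\la')$, this product equals $(6\la+(7-l)\la')(5\la+(6-l)\la')$. It is not zero, a contradiction.
\end{proof}

We can now choose the normalized eigenvalue so that
\begin{equation}\label{good}
a\in\mathbb Q\text{ and }a>-2,\qquad\text{or none of }2a,\ 3a,\ 5a/2\text{ is an integer.}
\end{equation}
Indeed, the first alternative can be arranged if the ratio is a negative rational number. Otherwise the second can be arranged, by Lemma \ref{resonance}. We have $a\neq-4/3$ because $h\neq2$. We have $a\neq-1,-3/2$ because these parameters are classical.

By \eqref{good} and \eqref{trace}, all $\pi_n$ exist and are nonzero. So in some extension $\g$ has extremal elements $e,f$ with $(e,f)=1$.

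\subsection{Root subalgebras}
Let $\fs$ be a simple Lie algebra over $\mathbb K$ of type $A$ or $E$, with Cartan subalgebra $\ft$. Suppose we have a homomorphism $\fs\to\Hom(\one,\g)$ in an extension, which sends two opposite root vectors to $e$ and $f$. We then call $\fs$ a \emph{root subalgebra}. We have just found one of type $A_1$.

The operator $(\ad e)^2$ vanishes on the orthogonal complement of $\fs$. The algebra $U(\fs)/(e^2)$ is finite dimensional and semisimple, and its simple modules are trivial or minuscule. Hence
\[
\g=\fs\oplus\cc\oplus\bigoplus_{V\text{ minuscule}}V\otimes R_V,
\]
where $\cc$ is the centralizer of $\fs$. Let $\g_\mu$ be the weight spaces, and let $\Om_0$ be the Casimir tensor of $\g_0=\ft\oplus\cc$.

Put $C_\mu=\sum\ad(u_i)\ad(u^i)$, where $u_i$ and $u^i$ are dual bases of $\g_\mu$ and $\g_{-\mu}$. Then $(z',C_\mu z)$ is the trace of $\ad z\ad z'$ on $\g_\mu$. Let $z\in\g_\nu$, and let $T\in\ft$ be orthogonal to $\nu$ and to $z$. Equation \eqref{exc2} gives
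\begin{equation}\label{Csum}
\sum_\mu(\mu,T)^2C_\mu z=\beta(T,T)z .
\end{equation}
Taking $z\in\cc$ shows that $\cc$ is a summand of $\bigoplus_{\mu\neq0}\g_\mu\otimes\g_\mu^*$. So $\g$ is finite as soon as all $\g_\mu$ with $\mu\neq0$ are finite.

Let $\mu$ be a weight which is not a root, and let $\gamma$ be a root with $(\mu,\gamma)=1$. Define $\Gamma:\g_\mu\otimes\g_\mu\to\g_{2\mu-\gamma}$ by $\Gamma(x\otimes y)=[x,[e_{-\gamma},y]]$. Let $\Gamma'$ be the transpose of the same map for $-\mu$ and $-\gamma$. The Jacobi identity gives
\begin{equation}\label{Gamma}
\Om_0=1+\sigma-\Gamma'\Gamma,\qquad\Gamma\Gamma'=C_\mu .
\end{equation}
For $\fs=\fsl_n$ we write $\ep_i$ for the weights of $\mathbb K^n$, and put $U_n=\g_{\ep_1}$ and $W_n=\g_{\ep_1+\ep_2}$.

\begin{lemma}\label{data}\
\begin{enumerate}
\item The dimensions of $U_2,U_3,U_4,W_4,W_5$ are $6a+8$, $3a+3$, $2a$, $a+2$, $(a+2)/2$.
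\item Let $n\leq4$, $\mu=\ep_1$, $\gamma=\ep_1-\ep_2$ and $b=a+6-2n$. Then $\Gamma\Gamma'=b+2$ on $\cc$ if $n=2$, and on $W_n$ if $n=3,4$. Hence $(\Om_0-2)(\Om_0+b)=0$ on $S^2U_n$.
\item For $n=3,4$ the partial trace of $\Om_0$ on $U_n\otimes U_n$ is $g=\frac{n-1}n\dim U_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Compare the weights with $\tr(\ad T)^2=2h(T,T)$ and $\tr(\ad T)^4=3\beta(T,T)^2$.

(b) Apply \eqref{Csum} with $\nu=\ep_1+\ep_2$ and $T=\gamma$. On $\g_\nu$ we have $C_\mu=C_{\nu-\mu}$. The pairs $\{\mu,\nu-\mu\}$ which contribute are $\{\ep_1,\ep_2\}$ and $2(n-2)$ pairs containing a root. For the latter $C_\mu=1$. So $2C_{\ep_1}+4(n-2)=2\beta$. For $n=2$ observe that $\Gamma$ maps $S^2U_2$ into $\cc$.

(c) For $z\in\cc$ we have $\tr((\ad T)^3\ad z)=0$. So $z$ has trace $0$ on $U_n$, which means that $\sum[u_i,u^i]=(\dim U_n)\,\ep_1$.
\end{proof}

\begin{lemma}\label{quadric}
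Let $\fsl_4$ be a root subalgebra. If $a$ is a nonnegative integer, then $\La^{a+3}W_4=0$. If $a=0$, then also $U_4=0$, and $\g$ is finite.
\end{lemma}

\begin{proof}
Let $\mu$ be $\ep_1$ or $\ep_1+\ep_2$. Choose a rational $T$ near $\mu$ such that the weights $\nu\neq\mu$ with $(\nu,T)\geq(\mu,T)$ are all roots, say $m$ in number. The top $T$-eigenspace of $\La^{m+1}\g$ is $\g_\mu$, twisted by a character of $\g_0$. On tensor products of top eigenspaces $\Om$ acts as $\Om_0$. Hence \eqref{ss} holds for $\Om_0$ on $\g_\mu^{\otimes j}\otimes\g_\mu$.

For $W_4$ the weight $2\mu-\gamma$ is a root. So $\Gamma$ is a symmetric bilinear form, and $\Gamma'$ is its inverse. Let $I=\sum_i(\Gamma'\Gamma)_{i,j+1}$ on $\La^jW_4\otimes W_4$. It vanishes on $\La^{j+1}W_4$, and $\Om_0=j+1-I$ on the complement. We have $I^2=(a+3-j)I$. So $I=0$ for $j=a+3$. Its partial trace is $j$, hence $\La^jW_4=0$.

If $a=0$, then $(\Om_0-2)^2=0$ on $S^2U_4$. So $\Om_0=1+\sigma$ on $U_4\otimes U_4$, with partial trace $1$. By Lemma \ref{data}(c) this partial trace is $0$. Hence $U_4=0$.
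\end{proof}

\begin{proposition}\label{chain}
Either $\g$ is finite, or $\fsl_5$ is a root subalgebra in some extension.
\end{proposition}

\begin{proof}
Let $\fsl_n$ be a root subalgebra with $2\leq n\leq4$. By Lemma \ref{quadric} we may assume $b+2\neq0$.

Suppose we can adjoin $\Om_0$-extremal elements $u\in U_n$ and $u'\in U_n^*$ with $(u,u')=1$. Then $[u,[u,u']]=-2u$. Also $\Gamma(u\otimes u)=0$, by \eqref{Gamma} and Lemma \ref{data}(b). The same holds for $u'$. The other Chevalley--Serre relations for a node attached to an end of the Dynkin diagram follow from the weights. So we obtain a root subalgebra $\fsl_{n+1}$. It remains to study the idempotents $\pi_m$ for $U=U_n$, using Lemma \ref{JW}.

Let $n=2$, and write $J=m/2+J'$ with $J'$ coming from $\cc$. The Casimir element of $\cc$ acts on $U$ by $h-3/2$, as one sees from $\sum_\mu C_\mu=2h$. So it acts on $Y_m$ by $c=m(3m/2+h-3)$. Now $\Oa$ is an image of $Y_{m-1}$, so it is killed by $J+m+h-3$. We can therefore take
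\[
Q(z)=(z-m+1)(z+a+2)(z+m+h-3).
\]
The trace form of $\cc$ on $U$ is $\beta(\,,)$, its Killing form is $2(h-\beta)(\,,)$, and $U$ is symplectic. Hence $J',J'^2,J'^3$ have partial traces $0$, $\beta c$ and $-\beta(h-\beta)c/2$. This gives
\begin{align*}
Q(2m)&=3(m+1)(2m+a+2)(m+a+1),\\
\tr_UQ(J)&=3(m+a+2)(m+2a+2)(2m+3a+4).
\end{align*}
Both are nonzero for all $m\geq1$.

Let $n=3$ or $4$. Then $\Oa=0$, and we take $Q(z)=(z-m+1)(z+b)$. We have $Q(2m)\neq0$ and $\Om_0^2=(2-b)\Om_0+b(1+\sigma)$. The computation of \eqref{HEF} gives $\bH^2=\bH+2u\otimes u'$ on $U$, where now $\bH=\ad[u,u']$. So $J$ and $J^2$ have partial traces $mg$ and $m((2-b)g+b\dim U+b)+m(m-1)(g+2)$. Hence
\[
\tr_UQ(J)=\begin{cases}(2m+3a)(m+a+1)&\text{if }n=3,\\ 2(m+a)(m+a-2)&\text{if }n=4.\end{cases}
\]
This vanishes only for $m=1$ and $(n,a)=(3,-2/3)$ or $(4,1)$. So all $\pi_m$ are nonzero, unless we are in one of these two cases and $\pi_2=0$.

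In that event $\Om_0=-\frac b2(1+\sigma)$ with $b\neq0$, and $\Gamma$ identifies $S^2U$ with $W_n$. As $\dim U=n-2$, we may assume $U=\one^{\oplus(n-2)}\oplus U'$. Let $\rho$ be the projection onto $U'$. It has trace $0$, so $z=-\frac2b\sum[\rho u_i,u^i]$ lies in $\cc$ and acts on $U$ as $\rho$. Thus its eigenvalues on $W_n$ are among $0,1,2$. But $W_3\cong U^*$ and $W_4\cong W_4^*$ as $\cc$-modules. So the eigenvalue $1$ does not occur, and $U'=0$. Hence $U$ and $W_n$ are finite, and so is $\g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We may assume that $\fsl_5$ is a root subalgebra and that $a\neq0$. Let $W=W_5$ and $w=\dim W=(a+2)/2$. Put $m=w$ if $w\in\{2,3\}$, and $m=4$ otherwise. By \eqref{good} and Section \ref{adjoin}, we may assume $W=\one^{\oplus m}\oplus W'$. Let $x_i\in W$ and $x^i\in W^*$ be the corresponding dual vectors.

For $W$ neither $2\mu$ nor $2\mu-\gamma$ is a weight. So $W$ is abelian, and \eqref{Gamma} gives
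\[
[[x,x'],y]=(x,x')y+(y,x')x\qquad(x,y\in W,\ x'\in W^*).
\]
Hence the $x_i$ and $x^i$ generate $\fsl_{m+1}$. Its Chevalley generators are $x_1,[x_2,x^1],\dots,[x_m,x^{m-1}]$ and their opposites. All but the first pair commute with $\fsl_5$. By weights, the first pair is attached to an inner node of $A_4$. By Serre's theorem we obtain a root subalgebra of type $E_{m+4}$.

The algebra of type $E_8$ has no minuscule modules, so $\g$ is finite if $m=4$. Let $m=w\leq3$. We have $W_4\cong W\oplus W^*$, so Lemma \ref{quadric} gives $W'=0$. The minuscule modules of $E_6$ and $E_7$ contain $\La^2\mathbb K^5$ or its dual. Hence all $R_V$ vanish, and again $\g$ is finite.
\end{proof}

\section{Classification}

\subsection{Return to characteristic $p$}
Let $\g$ be a simple invariantless linearly reductive Lie algebra in $\Ver_p$.

\begin{lemma}\label{matrix}
If $U(\g)$ has a quotient $M$ as in Theorem \ref{algebra}, then $\g\cong\Lie_p(G)$ with $G$ of type $A$, $B$ or $D$.
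\end{lemma}

\begin{proof}
On an $M$-module, $L_3$ acts both canonically and through $\g$. The difference of the two actions is an action commuting with $\g$. Decomposing under $U(L_3)$, we find a simple $M$-module $X$ on which the two actions agree. Then $(X\otimes X^*)^\g$ is a sum of copies of $\one$ and $\Pi$. It equals $\one$, because $X$ is simple and $\dim X\neq0$.

So the submodules of $X\otimes X^*$ for the action on the first factor are the $X\otimes Y$ with $Y\subset X^*$. Hence $M\to X\otimes X^*$ is onto. By complete reducibility its kernel is generated by a central idempotent. As $M^\g=\one$, the kernel is zero.

If $M=\one\oplus\g$, then $X\otimes X^*$ contains $\one$ only once in $\Ver_p$. So $X=L_n$ and $\g=\fsl(L_n)=\Lie_p(SL_n)$.

Otherwise the anti-involution gives an isomorphism of modules $X^*\cong X\otimes L$ with $L$ invertible. As $\dim X\neq0$, we have $L=\one$. After tensoring $X$ by $\Pi$ if necessary, the resulting form is symmetric, and $\g=\mathfrak{so}(X)\cong\La^2X$. This object does not contain $\one$. So $X$ is a sum of distinct $L_i$ with $i$ odd. Each of them except $L_1$ contributes a copy of $L_3$ to $\g$. By Corollary \ref{metric}, $X$ is $L_n$ or $\one\oplus L_n$. Thus $\g$ is $\Lie_p(SO_n)$ or $\Lie_p(SO_{n+1})$.
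\end{proof}

Type $C$ is included here, since $\Lie_p(Sp_{2n})\cong\Lie_p(SO_{p-2n})$.

\begin{lemma}\label{bounded}
Fix $N$. If $p$ is large enough and $\La^N\g=0$, then $\g\cong\Lie_p(G)$ for some $G$.
\end{lemma}

\begin{proof}
We have $\g=L_{i_1}\oplus\dots\oplus L_{i_r}$ with $\sum i_\nu<N$. Semisimplification is fully faithful on $SL_2$-modules with weights at most $p-2$. So $\g$ is the image of an ordinary Lie algebra $\tilde\g$ of dimension less than $N$ with an action of $SL_2$.

Take an ultraproduct of these algebras over infinitely many $p$. By Corollary \ref{metric} it is a simple Lie algebra in characteristic $0$ with an $\fsl_2$-subalgebra. By Proposition \ref{derham}, the invariants in its exterior algebra have dimension $2^r$. So it has rank $r$. The centralizer of the nilpotent element of the $\fsl_2$ also has dimension $r$. Hence the $\fsl_2$ is principal, see \cite{Ko}. An isomorphism with the standard pair holds in almost all factors of the ultraproduct. So there are only finitely many exceptional $p$.
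\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{main}
There is a number $p_0$ with the following property. Let $k$ be algebraically closed of characteristic $p\geq p_0$. Then the invariantless linearly reductive Lie algebras in $\Ver_p$ are precisely the finite direct sums of algebras $\Lie_p(G)$, where $G$ is simple with Coxeter number less than $p$.
\end{theorem}

\begin{proof}
By Section \ref{forms} it suffices to treat simple algebras. Suppose there are counterexamples $\g_p$ for infinitely many primes. None of them is $L_3=\Lie_p(SL_2)$, so we can form their ultraproduct $\g$ as in Section \ref{idem}. By Theorems \ref{algebra} and \ref{finite}, either $U(\g)$ has a quotient $M$ as described there, or $\La^N\g=0$ for some $N$.

Each alternative asserts that finitely many morphisms satisfy finitely many equations. So it holds for infinitely many $\g_p$. This contradicts Lemma \ref{matrix} or Lemma \ref{bounded}.
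\end{proof}

Combining this with the reduction in \cite[Section 4]{CEO2}, which rests on \cite{O,CEO1}, we obtain the conjectured classification.

\begin{corollary}
Let $p\geq p_0$, and let $\mathcal D$ be a finitely generated semisimple symmetric tensor category of moderate growth over $k$, for instance a symmetric fusion category. Up to a change of the symmetry by signs, $\mathcal D$ is the equivariantization of a product $\Ver_p(G_1)\boxtimes\dots\boxtimes\Ver_p(G_m)$ by an ordinary linearly reductive group scheme. Here the $G_i$ are simple of adjoint type with Coxeter number less than $p$.
\end{corollary}

\emph{Remark:} The assumption that $p$ is large enters only after Section \ref{square}. For every $p\geq7$, a simple counterexample would have a nondegenerate Killing form and a single summand $L_3$, and $\Om$ would have at most three eigenvalues on $S^2_0\g$.

\end{document}
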